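\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem{exmp}[thm]{Example}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cM{{\mathcal M}}
\def\cT{{\mathcal T}}
\def\res{\operatorname{res}}
\def\VP{\mathsf{VP}}
\def\VBP{\mathsf{VBP}}

\title{Determinantal Complexity of the Sparse Resultant\\ in Many Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that sparse resultants of polynomial degree are complete for
Valiant's class $\VP$. As a consequence, all sparse resultants have
determinantal formulas of size polynomial in their degree and number
of coefficients if and only if $\VP=\VBP$. The same holds for sparse
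discriminants. For unmixed systems we prove an unconditional upper
bound. In any number of variables and for any support, the resultant
is exactly the determinant of a matrix of size
$\sigma^{O(\log\log\sigma)}$ with affine linear entries, where
$\sigma$ is its degree plus its number of coefficients. The
construction rests on the Eakin--Sathaye bound for reduction numbers.
\end{abstract}

\section{Introduction}

A system of $n+1$ equations in $n$ unknowns usually has no solution,
and its resultant is the polynomial condition on the coefficients that
detects the exceptions. When the equations have few monomials, the
appropriate notion is the \emph{sparse resultant} \cite{GKZ,Stu}. Its
degree is governed by mixed volumes and can be small even when $n$ is
large.

To be precise, let $\cA=(A_0,\dots,A_n)$ be nonempty finite subsets of
$\ZZ^n$, and consider Laurent polynomials with indeterminate
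coefficients
\[
f_i=\sum_{a\in A_i}u_{ia}x^a,\qquad i=0,\dots,n .
\]
Let $N=\sum|A_i|$, and let $Z_\cA\subset\CC^N$ be the Zariski closure
of the set of coefficient vectors for which the $f_i$ have a common
root in $(\CC^*)^n$. This variety is irreducible.

\begin{defn}
If $Z_\cA$ is a hypersurface, the \emph{sparse resultant} $\res_\cA$
is its irreducible equation, and we put
\[
\sigma=\sigma(\cA)=N+\deg\res_\cA .
\]
A \emph{determinantal formula} of size $r$ is an $r\times r$ matrix of
affine linear forms in the $u_{ia}$ whose determinant is $\res_\cA$.
\end{defn}

For $n=1$, Sylvester's matrix gives a formula whose size is the degree
of the resultant. One of the main aims of sparse elimination has been
to find matrices for general $n$ whose size is likewise controlled by
the degree; see the survey \cite{CEK}. Canny and Emiris \cite{CE}
constructed a matrix whose determinant is a multiple of the resultant.
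The extraneous factor can be expressed as a minor \cite{Dan,DJS}, and
Kaltofen and Koiran \cite{KK} showed how to turn such a quotient into
one determinant. These matrices are indexed by the lattice points of a
Minkowski sum, and their size can exceed the degree by a factor
exponential in $n$. We ask whether there is always a determinantal
formula of size polynomial in $\sigma$.

More is known if determinants are replaced by arithmetic circuits.
Jeronimo, Krick, Sabia and Sombra \cite{JKSS} treated unmixed
resultants. Jeronimo and Sabia \cite{JS} showed that every sparse
resultant, taken with its natural multiplicity, has a circuit of size
polynomial in its degree, its number of coefficients and the bit
length of the exponents. The classical simulation of circuits by
determinants \cite{Hya,Val} then gives formulas of quasi-polynomial
size, with an exponent logarithmic in the degree.

Let $\VP$ and $\VBP$ be the classes of families of polynomial degree
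that have circuits, respectively determinantal formulas, of polynomial
size. Our first theorem places the sparse resultant exactly in this
classification.

\begin{thm}\label{thm1}
\begin{enumerate}
\item[(a)] There is an absolute constant $C$ such that every sparse
resultant has an arithmetic circuit of size at most $\sigma^C$.
\item[(b)] There are explicit supports $\cA_m$, $m\ge2$, consisting of
monomials of degree at most two, with $\sigma(\cA_m)=O(m^5)$, such
that the family $(\res_{\cA_m})$ is $\VP$-complete under projections.
\item[(c)] There is an absolute constant $C$ such that every sparse
resultant has a determinantal formula of size at most $\sigma^C$ if
and only if $\VP=\VBP$.
\end{enumerate}
\end{thm}

Part (a) is a version of the theorem of \cite{JS} with no dependence
on the exponents or on the multiplicity, as is needed for (c). Part
(b) also bears on the problem of finding natural $\VP$-complete
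families \cite{Bur,SY}. Earlier examples include graph homomorphism
polynomials \cite{DMMRS,MS} and modified determinants \cite{CLP}. To
our knowledge, no polynomial from classical elimination theory was
known to be $\VP$-complete.

The supports in (b) are far from equal to one another. When all the
supports coincide, a nearly polynomial formula exists unconditionally.

\begin{thm}\label{thm2}
There is an absolute constant $C$ with the following property. Let
$A\subset\ZZ^n$ be a finite set which affinely generates $\ZZ^n$, and
let $\cA=(A,\dots,A)$. Then $\res_\cA$ has a determinantal formula of
size at most
\[
\sigma^{\,C\log\log\sigma}.
\]
\end{thm}

The results quoted above yield sizes $(2^n\sigma)^{O(1)}$ and
$\sigma^{O(\log\sigma)}$ in this case. We have not been able to remove
the factor $\log\log\sigma$ from the exponent. Throughout, complex
constants are allowed, as is usual in Valiant's model, and we make no
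claim about the time needed to find the formulas.

Section \ref{s:setup} collects what we need about resultants,
circuits and branching programs. Section \ref{s:proof} proves Theorem
\ref{thm1} and its analogue for discriminants. In Section
\ref{s:construct} we obtain the unmixed resultant from the
multiplication tables of a graded ring, and show how to extend such a
table by many degrees at once. Section \ref{s:size} counts the
extensions that are needed and completes the proof of Theorem
\ref{thm2}.

\section{Notation and Background}\label{s:setup}

Logarithms are to base $2$, and all implied constants are absolute.

\subsection{Resultants and discriminants}

The polynomial $f_i$ vanishes at $x\in(\CC^*)^n$ exactly when the
numbers $\lambda_{ia}=u_{ia}x^a$ add up to zero. Writing
$x=e^{-\tau}$, we see that $Z_\cA$ is the closure of the image of the
map
\begin{equation}\label{e:param}
\Lambda\times\CC^n\longrightarrow\CC^N,\qquad
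(\lambda,\tau)\longmapsto
\bigl(\lambda_{ia}\,e^{\langle a,\tau\rangle}\bigr)_{i,a},
\end{equation}
where $\Lambda$ is the linear space defined by
$\sum_a\lambda_{ia}=0$ for all $i$. In particular $Z_\cA$ is
irreducible.

For a single support $A$, let $\nabla_A\subset\CC^A$ be the closure of
the set of polynomials which have a singular zero in the torus. If
$\nabla_A$ is a hypersurface, its equation is the \emph{sparse
discriminant} of $A$, and we again write $\sigma$ for its degree plus
its number of coefficients. The variety $\nabla_A$ also has a
parametrization \eqref{e:param}, with $\Lambda$ defined by
$\sum\lambda_a=0$ and $\sum\lambda_a a=0$.

In the unmixed case we use the following standard facts
\cite[Chapters 6 and 8]{GKZ}.

\begin{prop}\label{p:degree}
Suppose that $A$ affinely generates $\ZZ^n$, and let $V$ be the
normalized volume of its convex hull. Then $n$ generic polynomials
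with support $A$ have $V$ common roots in the torus. The resultant of
$(A,\dots,A)$ has degree $V$ in each group of coefficients, so that
$\sigma=(n+1)(|A|+V)$.
\end{prop}

\subsection{Circuits and branching programs}

An \emph{arithmetic circuit} computes polynomials from variables and
complex constants by additions and multiplications. Its size is its
number of nodes, inputs included. A \emph{branching program} is an
acyclic directed graph with a source and a sink, whose edges are
labeled by variables or constants. It computes the sum, over all paths
from source to sink, of the product of the labels. Its size is its
number of edges. For example, an entry of a product of $s$ matrices of
size at most $s$, with variables or constants as entries, has a
branching program of size $s^{O(1)}$.

\begin{prop}\label{p:tools}
Let $s,d,r\ge2$.
\begin{enumerate}
\item[(a)] {\rm\cite{Str}} If $F$ has a circuit of size $s$, then its
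homogeneous parts of degree at most $d$ have circuits of size
$O(sd^2)$. If $G$ and $H\neq0$ have circuits of size $s$ and $G/H$ is
a polynomial of degree at most $d$, then $G/H$ has a circuit of size
$(sd)^{O(1)}$.
\item[(b)] {\rm\cite{Val,MV}} A polynomial with a branching program of
size $s$ has a determinantal formula of size $O(s)$. The $r\times r$
determinant has a branching program, and hence a circuit, of size
$r^{O(1)}$.
\item[(c)] {\rm\cite{ST}} Every factor of a nonzero complex polynomial
with a branching program of size $s$ has a branching program of size
$s^{O(1)}$.
\end{enumerate}
\end{prop}

Consider families $(F_m)$ whose degrees and numbers of variables are
polynomially bounded in $m$. Such a family is in $\VP$ if it has
circuits of polynomial size. It is in $\VBP$ if it has branching
programs, or equivalently determinantal formulas, of polynomial size.
We have $\VBP\subset\VP$. A \emph{projection} of a polynomial is
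obtained by replacing each variable with a variable or a constant. A
family $(F_m)\in\VP$ is \emph{$\VP$-complete} if, for every
$(G_j)\in\VP$, each $G_j$ is a projection of some $F_m$ with $m$
polynomially bounded in $j$. See \cite{Bur} for these notions.

\section{Proof of Theorem \ref{thm1}}\label{s:proof}

We begin by defining the supports $\cA_m$. Take unknowns $x_{t,k}$ for
$1\le t<m$ and $1\le k\le m$, and one more unknown $x_{m,1}$. Thus
$n=m(m-1)+1\le m^2$. Put $\cM_1=\{1\}$, and for $t\ge2$ let $\cM_t$ be
the set of all monomials $x_{r,i}\,x_{t-r,j}$ with $0<r<t$. The system
has one equation for each unknown and one further equation:
\begin{equation}\label{e:system}
\begin{split}
f_{t,k}&=b_{t,k}\,x_{t,k}+\sum_{\mu\in\cM_t}c_{t,k,\mu}\,\mu,\\
f_0&=b_0+c_0\,x_{m,1}.
\end{split}
\end{equation}
Let $\cA_m$ be its tuple of supports. Since $|\cM_t|\le m^3$, there
are $O(m^5)$ coefficients.

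The equations $f_{t,k}=0$ can be solved in order of increasing $t$.
The solution $x_{t,k}=\xi_{t,k}$ is a polynomial in the $c$'s and in
the inverses of the $b$'s. It is not zero, because it is positive when
every $b_{t,k}=-1$ and every $c_{t,k,\mu}=1$. Let $D$ be the smallest
monomial in the $b_{t,k}$ for which $D\xi_{m,1}$ is a polynomial.

\begin{prop}\label{p:resm}
The resultant of \eqref{e:system} is $b_0D+c_0D\xi_{m,1}$. Its degree
is at most $2m^3$.
\end{prop}

\begin{proof}
Call this polynomial $F$. It is linear in $(b_0,c_0)$, and its two
coefficients are nonzero and coprime by the choice of $D$. Hence $F$
is irreducible.

Let $U$ be the open set where no $b_{t,k}$ and no $\xi_{t,k}$
vanishes. At a point of $U$, the system has a root in the torus if and
only if $F=0$. So $Z_{\cA_m}$ is not the whole space. The hypersurface
$F=0$ meets $U$, because $U$ imposes no condition on $b_0$. It is
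therefore contained in the irreducible variety $Z_{\cA_m}$, and the
two are equal.

By induction on $t$, every term of $\xi_{t,k}$ is a constant times a
product of $2t-1$ of the $c$'s divided by a product of $2t-1$ of the
$b$'s. Thus $D$ divides $\prod b_{t,k}^{2m-1}$, and $D\xi_{m,1}$ has
the same degree as $D$. This gives $\deg F\le m^2(2m-1)+1\le2m^3$.
\end{proof}

Next we show that \eqref{e:system} simulates every circuit. The
argument is the usual homogeneous normal form used to build universal
circuits \cite{Raz,SY}.

\begin{prop}\label{p:universal}
Let $G$ be a polynomial of degree at most $d$, where $d\ge1$, with a
circuit of size $s$. Then $G$ is a projection of $\res_{\cA_m}$ for
$m=sd+1$.
\end{prop}

\begin{proof}
Put $W_0=\CC$. For $t\ge1$, let $W_t$ be the span of the degree $t$
parts of the polynomials computed at the nodes of the circuit. Then
$\dim W_t\le s$, and $W_1$ is spanned by the input variables. We claim
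that
\[
W_t\subset\sum_{0<r<t}W_rW_{t-r}\qquad(t\ge2).
\]
This follows by induction along the circuit. An input has no part of
degree $t$, and addition preserves the inclusion. The degree $t$ part
of a product $gh$ is $g_0h_t+h_0g_t+\sum_{0<r<t}g_rh_{t-r}$, where
$g_0$ and $h_0$ are constants.

Now let $U_t=W_0+\dots+W_{\min(t,d)}$. These spaces have dimension at
most $m$, and $G\in U_m$. Since $1\in U_1$, the claim gives
$U_t\subset\sum_{0<r<t}U_rU_{t-r}$ for all $t\ge2$.

For each $t<m$ choose polynomials $p_{t,1},\dots,p_{t,m}$ spanning
$U_t$, where every $p_{1,k}$ is a variable or a constant. Put
$p_{m,1}=G$. For $t\ge2$ there are then constants $c_{t,k,\mu}$ with
$p_{t,k}=\sum_\mu c_{t,k,\mu}\,\mu(p)$. Substitute these constants,
together with $c_{1,k,1}=p_{1,k}$ and $b_{t,k}=-1$. Then $\xi_{t,k}$
becomes $p_{t,k}$, and $D$ becomes $\pm1$. Setting $b_0=0$ and
$c_0=\pm1$ turns the resultant into $G$.
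\end{proof}

The upper bound comes from the parametrization \eqref{e:param}. We
state it here and prove it in Section \ref{ss:circuits}.

\begin{prop}\label{p:circuit}
Suppose that the closure of the image of a map \eqref{e:param} is a
hypersurface in $\CC^N$, with irreducible equation $F$ of degree $d$.
Then $F$ has a circuit of size $(N+d)^{O(1)}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm1}]
Part (a) is Proposition \ref{p:circuit}. By Proposition \ref{p:resm}
we have $\sigma(\cA_m)=O(m^5)$, so the family $(\res_{\cA_m})$ is in
$\VP$. It is complete by Proposition \ref{p:universal}. This proves
(b).

If the constant in (c) exists, then this complete family lies in
$\VBP$. A projection of a determinantal formula is again a
determinantal formula, so $\VP=\VBP$.

Suppose that no such constant exists. Then for each $j$ there is a
sparse resultant $F_j$, with parameter $\sigma_j$, which has no
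determinantal formula of size at most $\sigma_j^{\,j}$. Polynomials of
bounded degree in a bounded number of variables have formulas of
bounded size. After passing to a subsequence, we may therefore assume
that the $\sigma_j$ are strictly increasing. Consider the family whose
$\sigma_j$-th member is $F_j$ and whose other members are zero. It is
in $\VP$ by (a), and it is not in $\VBP$.
\end{proof}

The Cayley trick carries the result over to discriminants.

\begin{cor}\label{c:disc}
Parts (a) and (c) of Theorem \ref{thm1} also hold for sparse
discriminants. There is a $\VP$-complete family of discriminants of
sparse cubic polynomials.
\end{cor}

\begin{proof}
Proposition \ref{p:circuit} applies to discriminants. So it is enough
to show that $\res_{\cA_m}$ is the discriminant of the support $A$ of
\[
g=f_0+\sum_{t,k}y_{t,k}f_{t,k},
\]
a cubic in the $2n$ unknowns $x,y$ with the same coefficients as
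\eqref{e:system}.

A singular zero of $g$ gives a common root of \eqref{e:system}, so
$\nabla_A\subset Z_{\cA_m}$. Conversely, take a point of
$Z_{\cA_m}\cap U$ and put $x=\xi$. The equations
$\partial g/\partial x_{t,k}=0$ form a triangular linear system for
$y$ with diagonal entries $b_{t,k}$. Its solution gives a singular
zero of $g$, and we must check that this zero lies in the torus for a
general point of $Z_{\cA_m}$.

Consider the point of $Z_{\cA_m}\cap U$ at which every $b_{t,k}=-1$
and every $c$ equals $1$. There $y_{m,1}=1$. Every other unknown
occurs in a monomial of $\cM_m$, so descending induction on $t$ shows
that all the $y_{t,k}$ are positive. Hence $\nabla_A$ contains a
nonempty open subset of $Z_{\cA_m}$.
\end{proof}

\begin{exmp}
For $m=2$, after renaming the unknowns and coefficients, the system is
\[
b_1x+a_1,\qquad b_2y+a_2,\qquad
b_3z+c_1x^2+c_2xy+c_3y^2,\qquad b_0+c_0z .
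\]
Here $D=b_1^2b_2^2b_3$, and the resultant is
\[
b_0b_1^2b_2^2b_3-c_0\bigl(c_1a_1^2b_2^2+c_2a_1a_2b_1b_2+c_3a_2^2b_1^2\bigr).
\]
\end{exmp}

\subsection{Circuits from a parametrization}\label{ss:circuits}

To prove Proposition \ref{p:circuit}, we compute one local branch of
the hypersurface as a power series. The equation is then recovered by
linear algebra, as in Kaltofen's factorization algorithm \cite{Kal}.
In \eqref{e:param} the exponents $a$ occur only as constants, which is
why their size plays no role.

\begin{proof}[Proof of Proposition \ref{p:circuit}]
The map \eqref{e:param} factors through a dominant morphism from
$\Lambda\times(\CC^*)^n$ to the hypersurface. By generic smoothness,
its differential has rank $N-1$ at some point. Restricting to a
suitable affine subspace through that point gives a map
$\psi:\CC^{N-1}\to\{F=0\}$ which is an immersion at $0$. Each
component of $\psi$ is an affine linear form times the exponential of
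a linear form.

Choose general affine coordinates $(z,y)=(z_1,\dots,z_{N-1},y)$ on
$\CC^N$, centered at $\psi(0)$. After scaling, $F$ is monic of degree
$d$ in $y$, and $z\circ\psi$ has invertible differential at $0$. After
a linear change of the parameters $\eta\in\CC^{N-1}$ we can write
\[
z\circ\psi(\eta)=\eta-g(\eta),
\]
where $g$ vanishes to order two. The inverse series $\eta(z)$
satisfies $\eta=z+g(\eta)$. The series
$\varphi(z)=y\circ\psi(\eta(z))$ satisfies $F(z,\varphi(z))=0$.

Replace each exponential by its Taylor polynomial of order $d^2$.
Starting from $\eta=0$, perform $d^2$ rounds of the iteration
$\eta\mapsto z+g(\eta)$. Each round makes one more degree correct. We
obtain a circuit of size $(N+d)^{O(1)}$ whose output agrees with
$\varphi$ up to degree $d^2$. By Proposition \ref{p:tools}(a), the
homogeneous parts of $\varphi$ up to this degree have circuits of size
$(N+d)^{O(1)}$.

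Now let $t$ be a new variable, and look for a polynomial
\[
H(t,y)=y^d+\sum_{j<d,\ i+j\le d}h_{ij}\,t^iy^j,\qquad h_{ij}\in\CC(z),
\]
such that
\begin{equation}\label{e:approx}
H(t,\varphi(tz))\equiv0\pmod{t^{d^2+1}}.
\end{equation}
This is a linear system for the $h_{ij}$, and its coefficients have
circuits of size $(N+d)^{O(1)}$. One solution is $F(tz,y)$. We show
that there is no other.

The substitution $z\mapsto tz$ is an automorphism of
$\CC[z,t^{\pm1},y]$, and $t$ does not divide $F(tz,y)$. Hence
$F(tz,y)$ is irreducible in $\CC[z,t,y]$, and by Gauss's lemma also in
$\CC(z)[t,y]$. For any solution $H$, the Sylvester resultant of $H$
and $F(tz,y)$ with respect to $y$ has degree at most $d^2$ in $t$. It
belongs to the ideal generated by these two polynomials. Substituting
$y=\varphi(tz)$ shows that it is divisible by $t^{d^2+1}$, so it is
zero. Thus $F(tz,y)$ divides $H$. Both are monic of degree $d$ in $y$,
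so they are equal.

Solve \eqref{e:approx} by Cramer's rule and put $t=1$. This expresses
$F$ as a quotient of two polynomials with circuits of size
$(N+d)^{O(1)}$. Proposition \ref{p:tools}(a) removes the division.
\end{proof}

\section{Constructing the unmixed resultant matrix}\label{s:construct}

From now on $\cA=(A,\dots,A)$, where $A$ affinely generates $\ZZ^n$.
Let $P$ be the convex hull of $A$ and $V$ its normalized volume. By
Proposition \ref{p:degree}, each of $n+1$, $|A|$ and $V$ is at most
$\sigma$.

\subsection{Multiplication tables}

Let $K$ be the field of rational functions in the coefficients of
$f_1,\dots,f_n$. Let $M=\bigoplus_{j\ge0}M_j$ be the Ehrhart ring of
$P$ over $K$. The lattice points of $jP$ form a basis of $M_j$, and we
call them the \emph{monomials} of degree $j$. For $a\in A$, write
$z_a\in M_1$ for the corresponding monomial, and regard $f_i$ as
$\sum_a u_{ia}z_a$.

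The ring $M$ is Cohen--Macaulay of dimension $n+1$ \cite{Hoc}, and it
is finite over the subring generated by the $z_a$. Its Hilbert series
is $h(t)/(1-t)^{n+1}$, where $h$ has nonnegative coefficients,
$\deg h\le n$ and $h(1)=V$ \cite{Sta}. Any $n+1$ general linear
combinations of the $z_a$ form a system of parameters, and hence a
regular sequence. Two consequences will be used.

First, the graded ring $Q=M/(f_1,\dots,f_n)$ has Hilbert series
$h(t)/(1-t)$. Therefore
\begin{equation}\label{e:hilb}
\dim_KQ_j\le V\ \text{ for all } j,\qquad
\dim_KQ_n=\dim_KQ_{n+1}=V .
\end{equation}

Second, let $\Omega$ be the set of monomials of $M$ outside the ideal
generated by the $z_a$. This ideal contains a system of parameters of
colength $V$, so $|\Omega|\le V$. By induction on the degree, every
monomial of $M$ has the form $z_{a_1}\cdots z_{a_l}\,\omega$ with
$\omega\in\Omega$ and $l\ge0$.

Fix for each $j$ a basis $\cB_j$ of $Q_j$ consisting of monomials. Let
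$T_{a,j}$ be the matrix of multiplication by $z_a$ from $Q_j$ to
$Q_{j+1}$.

\begin{defn}
The \emph{table} $\cT_k$ is the list consisting of the coefficients of
$f_1,\dots,f_n$ and all entries of the matrices $T_{a,j}$ with
$a\in A$ and $j<k$. A list of elements of $K$ has \emph{cost at most
$c$} if it can be written as $(p_1/p_0,p_2/p_0,\dots)$, where
$p_0\ne0$ and each $p_i$ is a polynomial with a branching program of
size at most $c$.
\end{defn}

\begin{prop}\label{p:final}
If $\cT_{n+1}$ has cost at most $c$, then $\res_\cA$ has a
determinantal formula of size $(\sigma c)^{O(1)}$.
\end{prop}

\begin{proof}
Write $u_0=(u_{0a})_{a\in A}$, and consider
\[
\Delta=\det\Bigl(\sum_{a\in A}u_{0a}T_{a,n}\Bigr)\in K[u_0].
\]
The matrix is square by \eqref{e:hilb}. Its determinant is nonzero
because a generic $f_0$ is a nonzerodivisor on $Q$. If $p_0$ is the
common denominator of the table, then $p_0^V\Delta$ is a nonzero
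polynomial in all the $u_{ia}$. By Proposition \ref{p:tools}(b), it
has a branching program of size $\sigma^{O(1)}c$.

Let $\xi\in(\overline K^*)^n$ be a common root of $f_1,\dots,f_n$.
Evaluation at $\xi$ is a nonzero linear functional on
$Q_{n+1}\otimes\overline K$. If $f_0(\xi)=0$, this functional vanishes
on $f_0Q_n$. Hence the linear form $\sum_a u_{0a}\xi^a$ divides
$\Delta$ in $\overline K[u_0]$. It also divides $\res_\cA$, so
$\Delta$ and $\res_\cA$ have a common factor in $K[u_0]$.

Since $\res_\cA$ is irreducible and involves $u_0$, Gauss's lemma
shows that it divides the polynomial $p_0^V\Delta$. Now apply parts
(c) and (b) of Proposition \ref{p:tools}.
\end{proof}

The tables will be computed by solving linear systems. The next lemma
says that one round of linear algebra multiplies the cost by a
polynomial factor.

\begin{lem}\label{l:solve}
Let $y$ be a list of cost at most $c$, and let $s\ge2$. Suppose we are
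given at most $s$ solvable linear systems over $K$, each with at most
$s$ equations and $s$ unknowns. Suppose that every coefficient and
right hand side is the value at $y$ of a polynomial with a branching
program of size at most $s$. Then solutions can be chosen so that the
list formed by $y$ and all the solutions has cost at most
$s^{O(1)}c$.
\end{lem}

\begin{proof}
Combine the systems into one block diagonal system. Choose a
nonsingular square submatrix of maximal size, and set the remaining
unknowns equal to zero. By Cramer's rule and Proposition
\ref{p:tools}(b), the entries of the new list have the form
$G_i(y)/G_0(y)$, where $G_0(y)\ne0$ and each $G_i$ has a branching
program of size at most $s'=s^{O(1)}$. For the old entries we use
$y_j=y_jG_0(y)/G_0(y)$.

We homogenize these programs with a new variable $y_0$. Discard
isolated vertices, and number the remaining vertices, at most $2s'$ of
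them, so that every edge increases the number. Replace an edge from
$i$ to $j$ by a path which carries the old label together with $j-i$
copies of $y_0$ if the label is a constant, or $j-i-1$ copies if it is
a variable. After appending a path of copies of $y_0$ at the sink, we
have a program of size $O(s'^2)$ for $y_0^{2s'}G_i(y/y_0)$.

Write $y_j=p_j/p_0$ as in the definition of cost. For each $j\ge0$,
replace every edge labeled $y_j$ by a program for $p_j$. This gives
programs of size $O(s'^2c)$ for the polynomials $p_0^{2s'}G_i(y)$, and
these serve as the new numerators and denominator.
\end{proof}

In particular $\cT_1$ has cost $\sigma^{O(1)}$. Indeed, its entries
are found by expressing each $z_a$ in terms of $\cB_1$ and
$f_1,\dots,f_n$ in the space $M_1$, which has dimension at most $V+n$.

\subsection{Extending a table}

The same method cannot be applied directly in degree $n+1$, because
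the dimension of $M_{n+1}$ is exponential in $n$. Nor can we afford to
advance one degree at a time, since that would apply Lemma
\ref{l:solve} about $n$ times. Instead we use the small Hilbert
function \eqref{e:hilb} to replace the $z_a$ by a few variables. The
tool is the theorem of Eakin and Sathaye \cite{EaS}, in its graded
form \cite{Cav}.

\begin{thm}[Eakin--Sathaye]\label{t:ES}
Let $B$ be a standard graded algebra over an infinite field, and let
$k,\delta\ge1$. If $\dim B_k<\binom{k+\delta}{\delta}$, then there are
$\theta_1,\dots,\theta_\delta\in B_1$ with
$B_k=\theta_1B_{k-1}+\dots+\theta_\delta B_{k-1}$.
\end{thm}

\begin{prop}\label{p:jump}
Let $1\le k<k'\le n+1$, and let $\delta\ge1$ satisfy
$\binom{k+\delta}{\delta}>V$. Put $E=\binom{k'+\delta}{\delta}$. If
$\cT_k$ has cost at most $c$, then $\cT_{k'}$ has cost at most
$(\sigma E)^{O(1)}c$.
\end{prop}

\begin{proof}
We apply Lemma \ref{l:solve} twice, each time with
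$s=(\sigma E)^{O(1)}$. Note that $\delta\le E$.

\medskip\noindent\emph{Step 1: rewriting rules.}
Let $B\subset Q$ be the $K$-subalgebra generated by the $z_a$. By
\eqref{e:hilb} and Theorem \ref{t:ES}, there are linear combinations
$\theta_1,\dots,\theta_\delta$ of the $z_a$ with
$B_k=\sum_i\theta_iB_{k-1}$. This is a Zariski open condition on their
coefficients, and complex points are dense in affine space over $K$.
So we may take the coefficients to be complex numbers.

Choose products $\beta_1=1,\beta_2,\dots,\beta_r$ of the $z_a$ which
form a basis of $B_0\oplus\dots\oplus B_{k-1}$. Then $r\le kV$. For
all $a$ and $j$ there are identities in $Q$, with coefficients in $K$,
of the form
\begin{equation}\label{e:rules}
z_a\beta_j=
\begin{cases}
\displaystyle\sum_{\deg\beta_l=\deg\beta_j+1}\gamma_{ajl}\,\beta_l
 &\text{if }\deg\beta_j<k-1,\\[3ex]
\displaystyle\sum_{i=1}^{\delta}\ \sum_{\deg\beta_l=k-1}
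 \gamma_{ajil}\,\theta_i\beta_l
 &\text{if }\deg\beta_j=k-1 .
\end{cases}
\end{equation}
We view \eqref{e:rules} as linear systems for the $\gamma$'s, written
in the bases $\cB_0,\dots,\cB_k$. The coordinates of a product of at
most $k$ of the $z_a$ are entries of a product of matrices from
$\cT_k$. By Lemma \ref{l:solve}, the $\gamma$'s can be chosen so that
the list formed by them and $\cT_k$ has cost at most
$(\sigma E)^{O(1)}c$.

\medskip\noindent\emph{Step 2: a small module mapping to $Q$.}
Let $F$ be the free graded module over $K[t_1,\dots,t_\delta]$ with
basis $e_{j,\omega}$, for $1\le j\le r$ and $\omega\in\Omega$. Here
each $t_i$ has degree one and $e_{j,\omega}$ has degree
$\deg\beta_j+\deg\omega$. Then
\begin{equation}\label{e:small}
\dim_KF_d\le r\,|\Omega|\,E\le kV^2E\qquad\text{for all } d\le k'.
\end{equation}
Define a graded $K$-linear map $\pi:F\to Q$ by
$\pi(t^\alpha e_{j,\omega})=\theta^\alpha\beta_j\,\omega$.

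For $a\in A$, let $X_a$ be the $K[t]$-linear endomorphism of $F$ which
sends $e_{j,\omega}$ to the right hand side of \eqref{e:rules}, with
$\theta_i$ replaced by $t_i$ and $\beta_l$ replaced by $e_{l,\omega}$.
It raises degrees by one. Multiplying \eqref{e:rules} by
$\theta^\alpha\omega$ in the ring $Q$ gives
\begin{equation}\label{e:lift}
\pi(X_av)=z_a\,\pi(v)\qquad(v\in F).
\end{equation}
In the basis $t^\alpha e_{j,\omega}$, every matrix entry of $X_a$ is
either zero or one of the $\gamma$'s.

The $X_a$ need not commute, so we work with words. Let $W$ be the
graded $K$-vector space with a basis of symbols $[w,\omega]$, where
$w=a_1\cdots a_l$ is a possibly empty word in the alphabet $A$ and
$\omega\in\Omega$. The symbol has degree $l+\deg\omega$. Write
$z_w=z_{a_1}\cdots z_{a_l}$, and define
\[
\phi:W\to F,\qquad
\phi[w,\omega]=X_{a_1}\cdots X_{a_l}\,e_{1,\omega}.
\]
By \eqref{e:lift}, $\pi\phi[w,\omega]=z_w\omega$.

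Let $J=\ker\pi\phi$. Every monomial of $M$ has the form $z_w\omega$.
Therefore $J$ is spanned by the following homogeneous elements:
\begin{equation}\label{e:kernel}
\begin{aligned}
&[w,\omega]-[w',\omega'] &&\text{where } z_w\omega=z_{w'}\omega'
 \text{ in } M,\\
&\sum_{a\in A}u_{ia}\,[aw,\omega] &&\text{where } 1\le i\le n .
\end{aligned}
\end{equation}
Indeed, the quotient of $W$ by the elements of the first kind is $M$,
and the elements of the second kind then span the ideal
$(f_1,\dots,f_n)$.

\medskip\noindent\emph{Step 3: reading off the table.}
Fix $d$ with $1\le d\le k'$. Among the elements \eqref{e:kernel} of
degree $d$, choose $\rho_1,\dots,\rho_q$ whose images under $\phi$
form a basis of $\phi(J_d)$. There may be exponentially many elements
\eqref{e:kernel}, but \eqref{e:small} gives $q\le kV^2E$.

For each monomial $\mu\in M_d$, choose a symbol $\tilde\mu=[w,\omega]$
with $z_w\omega=\mu$. Consider the following linear system in $F_d$,
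with unknowns $y_\nu$ and $y'_i$:
\begin{equation}\label{e:read}
\phi(\tilde\mu)=\sum_{\nu\in\cB_d}y_\nu\,\phi(\tilde\nu)
+\sum_{i=1}^q y'_i\,\phi(\rho_i).
\end{equation}
If the $y_\nu$ are the coordinates of $\mu$ in $Q_d$, then
$\tilde\mu-\sum y_\nu\tilde\nu$ lies in $J_d$. So \eqref{e:read} is
solvable. Conversely, applying $\pi$ shows that in every solution the
$y_\nu$ are these coordinates.

The system has at most $kV^2E$ equations and $V+q$ unknowns. Each
$\rho_i$ involves at most $|A|$ symbols, since $|A|\ge2$. The
coordinates of the image of a symbol under $\phi$ are entries of a
product of at most $k'$ matrices. These matrices have size at most
$kV^2E$, and their entries are zero or $\gamma$'s. Hence every
coefficient and right hand side of \eqref{e:read} has a branching
program of size $(\sigma E)^{O(1)}$ in the $\gamma$'s and the
$u_{ia}$.

The table $\cT_{k'}$ requires \eqref{e:read} only for the monomials
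$\mu=z_a\nu$ with $a\in A$, $\nu\in\cB_{d-1}$ and $d\le k'$. There are
at most $|A|Vk'$ of these. A second application of Lemma \ref{l:solve}
completes the proof.
\end{proof}

\section{Reduction numbers and the size of the matrix}\label{s:size}

It remains to choose the degrees at which Proposition \ref{p:jump} is
applied. Given $k$, let $\delta$ be the least positive integer with
$\binom{k+\delta}{\delta}>V$, and put
\begin{equation}\label{e:next}
k'=\min\Bigl(n+1,\ 2k+\bigl\lfloor k^2/\delta\bigr\rfloor\Bigr).
\end{equation}

\begin{lem}\label{l:count}
With this choice, $\binom{k'+\delta}{\delta}\le(k+1)^2V^2$. Starting
from $k=1$, the rule \eqref{e:next} reaches $n+1$ after
$O(\log\log\sigma)$ steps.
\end{lem}

\begin{proof}
By minimality, $\binom{k+\delta-1}{\delta-1}\le V$; this is also true
when $\delta=1$. Hence
\[
\binom{k+\delta}{\delta}
=\frac{k+\delta}{\delta}\binom{k+\delta-1}{\delta-1}\le(k+1)V .
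\]
For $1\le i\le\delta$ we have
\[
1+\frac{k'}{i}\le1+\frac{2k}{i}+\frac{k^2}{i\delta}
\le\Bigl(1+\frac ki\Bigr)^2 .
\]
Multiplying over $i$ gives
$\binom{k'+\delta}{\delta}\le\binom{k+\delta}{\delta}^2$, which proves
the first claim.

Let $\ell=\lceil\log(V+1)\rceil$. Until $n+1$ is reached, each step at
least doubles $k$. So after at most $\log\ell+2$ steps we have either
finished or reached $k\ge2\ell$. For such $k$,
\[
\binom{k+\ell}{\ell}\ge2^\ell>V,
\]
and therefore $\delta\le\ell$. From then on, every step except
possibly the last satisfies $k'/\ell\ge(k/\ell)^2$. Since $k/\ell\ge2$,
at most $\log\log(n+1)+1$ further steps are needed. Both $V$ and $n+1$
are at most $\sigma$, and $\sigma\ge6$, so the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The table $\cT_1$ has cost $\sigma^{O(1)}$. By Lemma \ref{l:count} and
Proposition \ref{p:jump}, each step \eqref{e:next} multiplies the cost
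by at most $\sigma^{O(1)}$, and there are $O(\log\log\sigma)$ steps.
Hence $\cT_{n+1}$ has cost $\sigma^{O(\log\log\sigma)}$. Proposition
\ref{p:final} now gives the required formula.
\end{proof}

\begin{exmp}
Take $V=n=10^6$. The successive values of $k$ and $\delta$ are as
follows.
\[
\begin{array}{c|ccccccc}
k&1&2&4&8&19&83&1888\\ \hline
\delta&10^6&1413&68&17&8&4&2
\end{array}
\]
The next step reaches $n+1$. Thus seven extensions suffice, where
repeated doubling would need twenty. In the last extension, the
products of the $z_a$ are tracked using only two variables.
\end{exmp}

\section{Conclusion}

Measured by their degree and number of coefficients, sparse resultants
and sparse discriminants have exactly the power of arithmetic
circuits. The existence of determinantal formulas of polynomial size
for all of them is equivalent to $\VP=\VBP$. For unmixed resultants,
that is, for Chow forms of projective toric varieties, we obtained
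exact formulas of size $\sigma^{O(\log\log\sigma)}$ in every
dimension.

Whether the unmixed resultant always has a formula of polynomial size
is not decided here. The determinant is itself the unmixed resultant
of the standard simplex, so a positive answer would make unmixed
resultants complete for $\VBP$. Our count of the extensions uses only
the bound $\dim Q_j\le V$, and finer information on the growth of $Q$
may shorten it. It would also be useful to construct the matrices of
Theorem \ref{thm2} efficiently from the support.

\end{document}
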